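\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Conjecture}{Conjecture}
\newcommand{\mA}{\mathbb{A}}
\newcommand{\mV}{\mathbb{V}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ind}{\operatorname{ind}}

\title[Whittaker periods for groups of type A]{The Ichino--Ikeda type formula of Whittaker periods for all groups of type A over global fields}
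\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11F67, 11F70; Secondary: 11F30, 11F72}

\begin{document}
\begin{abstract}
Morimoto proved the Lapid--Mao formula for quasi-split unitary groups over number fields. We prove it on the generic cuspidal spectrum of every quasi-split reductive group of type A over every global field. In positive characteristic we show that every elliptic Langlands parameter contributes to this spectrum, with the weight that Lapid and Mao predicted.
\end{abstract}
\maketitle

\section{Introduction}
Periods of automorphic forms often compute special values of $L$-functions. Ichino and Ikeda \cite{II} predicted the exact shape of such a relation for Gross--Prasad periods, and Lapid and Mao \cite{LM} did the same for Whittaker periods on any quasi-split group. Morimoto \cite{Mo} established their prediction for unitary groups over number fields. We extend his theorem to all groups of type A and all global fields.

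We first recall the conjecture. Let $F$ be a global field with adele ring $\mA$, and write $[Q]=Q(F)\backslash Q(\mA)$ for an $F$-group $Q$. Let $G$ be a quasi-split connected reductive group, $N$ a maximal unipotent subgroup and $\psi_N$ a non-degenerate character of $[N]$. For a cusp form $\varphi$ with unitary central character put
\[
\cW(\varphi)=\int_{[N]}\varphi(u)\psi_N(u)^{-1}\,du,
\]
and let $(\varphi,\varphi)$ be the mean value of $|\varphi|^2$ on $[G]$ modulo the split center. The \emph{generic spectrum} is the orthogonal complement of the cusp forms all of whose translates are killed by $\cW$. It is multiplicity free, and every irreducible cuspidal representation on which $\cW\ne0$ is isomorphic to one of its members.

Let $G_{\rm sc}$ be the simply connected cover of the derived group $G_{\rm der}$. For a large finite set $S$ of places put $\Delta^S=\prod_{v\notin S}q_v^{\dim G_{\rm sc}}/|G_{\rm sc}(\mathbb F_v)|$, and let $\mathrm{Ad}$ be the action of ${}^LG$ on the derived Lie algebra of $\widehat G$. Let $\pi$ be irreducible and cuspidal, with $\cW\neq0$ on $\pi$ and $L^S(1,\pi,\mathrm{Ad})$ finite and non-zero. By uniqueness of Whittaker models and the Casselman--Shalika formula there is a constant $m(\pi)$ such that, for $\varphi\in V_\pi$ and large $S$,
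\begin{equation}\label{formula}
|\cW(\varphi)|^2=m(\pi)\,\frac{\Delta^S}{L^S(1,\pi,\mathrm{Ad})}\int^{st}_{N(F_S)}(\pi(u)\varphi,\varphi)\,\psi_N(u)^{-1}\,du .
\end{equation}
Here $\int^{st}$ is the regularized integral of \cite[\S2]{LM}. At finite places it is the integral over any sufficiently large compact open subgroup.

Lapid and Mao expect the tempered elliptic parameters $\phi$ to give mutually orthogonal generic representations $\pi(\phi)$ with constants $|\cS_\phi|^{-1}$, where $\cS_\phi$ is Arthur's finite group. Different parameters may give isomorphic representations. On the generic spectrum the conjecture therefore reads as follows.

\begin{Conjecture}[cf.\ Conjecture 1.1 in \cite{LM}]\label{conj}
For $\pi$ in the generic spectrum,
\begin{equation}\label{mass}
m(\pi)=\sum_{\phi:\ \pi(\phi)\simeq\pi}|\cS_\phi|^{-1}.
\end{equation}
\end{Conjecture}

Over number fields, $\GL(n)$ and $\mathrm{SL}(n)$ were treated in \cite{LM}. Beuzart-Plessis and Chaudouard \cite{BPC} obtained the tempered case of $\rU(2n+1)$, and Morimoto \cite{Mo} obtained all of $\rU(n)$. Lapid, Mao and Morimoto \cite{LMM} have since treated symplectic and even orthogonal groups, assuming temperedness at infinity. For $G_2$ see \cite{G2}.

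Let $E/F$ be a separable quadratic extension with quadratic character $\eta$. Let $\rU(n)\subset\GU(n)$ be the quasi-split unitary and unitary similitude groups. A generic cuspidal representation of $\rU(n)$ has a base change
\begin{equation}\label{bc}
\Pi=\Pi_1\boxplus\cdots\boxplus\Pi_k,
\end{equation}
where the $\Pi_i$ are distinct unitary cuspidal representations of $\GL_{n_i}(\mA_E)$, $\sum n_i=n$, and $L(s,\Pi_i,\As^{(-1)^{n-1}})$ has a pole at $s=1$. For number fields see \cite[\S1]{Mo}. For function fields this is Lomel\'\i's theorem \cite[Theorem 6.1]{Lo2}, which also gives the equality of twisted $\gamma$-factors at every place. The sign of the Asai pole there is forced by the existence of a parameter with values in ${}^L\rU(n)$ \cite{VL}. For $\GU(n)$ we define $k$ by restriction to $\rU(n)$.

We say that $G$ is \emph{of type A} if all components of its absolute root system are of type A. In Section \ref{s:proof} we check that such a group can be written as
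\begin{equation}\label{present}
G=G^\sharp/Z,\qquad \widetilde G_{\rm der}\subset G^\sharp\subset\widetilde G,
\end{equation}
where $Z$ is a central induced torus and $\widetilde G$ is a product of Weil restrictions of groups $\GL(n)$ and $\GU(n)$. Let $\fX$ be the group of unitary characters of $\widetilde G(\mA)/\widetilde G(F)G^\sharp(\mA)$. It acts on the generic spectrum of $\widetilde G$ by twisting, and $\fX_{\tilde\pi}$ denotes the stabilizer of $\tilde\pi$.

\begin{theorem}\label{main1}
Let $F$ be any global field, $G$ a quasi-split group of type A, and $\pi$ a member of its generic spectrum. Then \eqref{formula} holds with the following constant.
\begin{enumerate}
\item $m(\pi)=1$ for $\GL(n)$, and $m(\pi)=2^{1-k}$ for $\rU(n)$.
\item For $\GU(n)$, $m(\pi)=2^{2-k}$ if $n$ is even and $\pi\otimes(\eta\circ\mathrm{sim})\simeq\pi$. Otherwise $m(\pi)=2^{1-k}$.
\item In general $m(\pi)=\sum_{\tilde\pi}m(\tilde\pi)/|\fX_{\tilde\pi}|$. The sum is over the finitely many $\fX$-orbits of members $\tilde\pi$ of the generic spectrum of $\widetilde G$ whose restriction to $G^\sharp(\mA)$ contains $\pi$, and $m(\tilde\pi)$ is the product of the constants in \textup{(1)} and \textup{(2)}.
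\end{enumerate}
\end{theorem}

In positive characteristic global parameters are available (we recall them in Section \ref{s:proof}), and Conjecture \ref{conj} can be proved as it stands.

\begin{theorem}\label{main2}
Let $F$ be a function field of any characteristic and $G$ a quasi-split group of type A. There is a surjection $\phi\mapsto\pi(\phi)$ from the elliptic parameters of $G$ onto the members of the generic spectrum with central character of finite order. It is compatible with Satake parameters and satisfies \eqref{mass}.
\end{theorem}

The condition on the central character can always be met by a twist, which does not affect \eqref{formula}.

\begin{Remark}
For number fields, Theorem \ref{main1}\,\textup{(1)} is due to \cite{LM} and \cite{Mo}. We deduce \textup{(2)} and \textup{(3)} from it by the method of \cite[\S3]{LM} and Mok's multiplicity one theorem. For function fields we neither use nor prove multiplicity one in the full cuspidal spectrum. In particular we prove \eqref{mass}, but we do not realize the $\pi(\phi)$ on mutually orthogonal spaces.
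\end{Remark}

The main tool in positive characteristic is an identity between two trace formulas. One is the Kuznetsov formula $J$ of $\rU(n)$. The other, $J'$, involves the Whittaker period and the $\GL_n(F)$-period on $\GL_n(E)$. The notation is defined in Section \ref{s:not}.

\begin{theorem}\label{main3}
Let $F$ be a function field. At every place $v$ there is an isomorphism $\cK_v\simeq\cK'_v$ between the spaces of test data for $J$ and $J'$ with the following properties.
\begin{enumerate}
\item The basic functions match at almost all places. At almost all split places so do their translates by corresponding Hecke operators.
\item $J(f)=J'(f')$ for all matching $f$ and $f'$.
\item If $\pi$ is generic cuspidal with base change $\Pi$, then $J_{\pi_v}(f_v)\doteq J'_{\Pi_v\otimes\mu_v}(f'_v)$ for all $v$ and all matching $f_v,f'_v$.
\end{enumerate}
\end{theorem}

This comparison was proposed by Flicker \cite{Fl2}; see \cite{GJR} for $n=3$. We realize both sides as one Fourier coefficient of a theta series on $\mathrm{Sp}_{2n}\backslash\rU(2n)$. This follows the plan of Mao and Rallis \cite{MR} for the metaplectic group, and uses the root exchange of \cite{GRS}, arranged in the manner of \cite{GGS}. The half that concerns $J'$ is related to \cite{JR} and to the recent preprint \cite{RTF}.

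The local constant is found by testing on Howe vectors, in the spirit of \cite{Ro,MW1}. Howe vectors and root exchange are also used in \cite{LMM} to compute the local constants for symplectic groups. Here we show that both local distributions have the same universal value on such vectors, so the argument is insensitive to ramification and to the characteristic. The use of Asai integrals on the spectral side is borrowed from \cite{BPCZ}.

Without multiplicity one, the step from $\rU(n)$ to $\GU(n)$ is not formal, because a generic representation might have several extensions that are not twists of each other. We exclude this with the local parameters of Genestier and Lafforgue \cite{GL}.

Section \ref{s:not} fixes notation. Section \ref{s:pull} constructs the matching and Section \ref{s:local} proves the local identity. Section \ref{s:U} treats $\rU(n)$, and Section \ref{s:proof} proves Theorems \ref{main1} and \ref{main2}.

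\section{Notation}\label{s:not}
In Sections \ref{s:not}--\ref{s:U}, $F$ is a function field and $G=\rU(n)$. Fix a non-trivial character $\psi$ of $\mA/F$, an element $\tau\in E^\times$ with $\bar\tau=-\tau$, and $\alpha\in E\setminus F$ with $\alpha+\bar\alpha=1$. Put $\Tr=\Tr_{E/F}$. For even $n$, let $\mu$ be a unitary character of $\mA_E^\times/E^\times$ extending $\eta$. For odd $n$, let $\mu=1$.

Local measures are defined by $F$-rational invariant forms and $\psi_v$. The sign $\doteq$ means equality up to a factor $|a|_v$, where $a\in F^\times$ is independent of $v$, of the representations and of the test functions. Such factors disappear in a product over a large set $S$. Groups act on functions by right translation. In local arguments we identify a group with its $F_v$-points.

\subsection{The two trace formulas}
Put $\bar i=n+1-i$. Let $A=\bigoplus_{i=1}^nEa_i$ with the hermitian form $(a_i,a_j)=\delta_{j,\bar i}$, linear in the first variable. Let $\nu$ be the self-adjoint operator $a_i\mapsto a_{i+1}$, $a_n\mapsto0$. Put
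\[
G=\rU(A),\qquad G'=\mathrm{Res}_{E/F}\GL_n,\qquad H=\GL_n,\qquad X'=H\backslash G'.
\]
Let $N,N',N_H$ be the upper unitriangular subgroups, and $P',P_H$ the mirabolic subgroups. Put
\[
\psi_N(u)=\psi\Big(\tau\sum u_{i,i+1}\Big),\qquad \psi_{N'}(u)=\psi\Big(\Tr\Big(\tau\sum u_{i,i+1}\Big)\Big).
\]
As $\tau$ varies we obtain all non-degenerate characters of $[N]$ up to conjugacy. Note that $\psi_{N'}$ is trivial on $N_H$.

Let $\cG_v=\ind_N^G\psi_N$ (compact induction) and $\cG'_v=C_c^\infty(X'(F_v))$. Their coinvariants for $(N,\psi_N)$ and $(N',\psi_{N'})$ are $\cK_v$ and $\cK'_v$. The basic functions $f_v^\circ$ and $f_v^{\prime\circ}$ are spherical, supported on $NG(\mathcal O_v)$ and $HG'(\mathcal O_v)$, and equal to $1$ at the identity. Globally put
\[
J(f)=\int_{[N]}\sum_{\gamma\in N(F)\backslash G(F)}f(\gamma u)\psi_N(u)^{-1}du,\qquad
J'(f')=\int_{[N']}\sum_{x\in X'(F)}f'(xu)\psi_{N'}(u)^{-1}du .
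\]

We realize a unitary generic representation of $G(F_v)$ or $G'(F_v)$ in its Whittaker model, with the inner product normalized by
\begin{equation}\label{norm}
\int^{st}\langle uW,W'\rangle\psi(u)^{-1}du=W(1)\overline{W'(1)} .
\end{equation}
For a tempered representation $\Sigma$ of $G'(F_v)$ put $\beta(W)=\int_{N_H\backslash P_H}W(p)\,dp$ and $\beta_W(g)=\beta(gW)$. We call $\Sigma$ \emph{distinguished} if $\beta$ is $H$-invariant. For unitary generic $\pi$ and distinguished $\Sigma$ put
\[
J_\pi(f)=\sum_WW(1)\int_{N\backslash G}f\,\overline W,\qquad J'_\Sigma(f')=\sum_WW(1)\int_{X'}f'\,\overline{\beta_W},
\]
where $W$ runs over an orthonormal basis. These factor through $\cK_v$ and $\cK'_v$.

\subsection{The space of symplectic forms}
Let $B$ be the hermitian plane with orthogonal basis $b_1,b_2$ of norms $1,-1$. Put $\mV=A\otimes B$ and $\bU=\rU(\mV)$, and denote the adjoint by $*$. Let $X$ be the $F$-variety of antilinear involutions $x$ of $\mV$ for which $\omega_x(w,w')=(w,xw')$ is alternating. The group $\bU$ acts on the right by conjugation. Over $E$, $\bU$ becomes $\GL(\mV)$ and $X$ becomes the variety of symplectic forms on $\mV$. Put $\cV=C_c^\infty(X(F_v))$, and let $\Phi^\circ$ be the characteristic function of $X(\mathcal O_v)$.

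Let $x_0\in X(F)$ exchange $a_i\otimes b_1$ and $a_i\otimes b_2$, and write $\omega_0=\omega_{x_0}$. The vectors $b_+=b_1+b_2$ and $b_-=\alpha b_1+\bar\alpha b_2$ are isotropic. Put $A_\bullet=A\otimes b_\bullet$. We identify $G$ with $\rU(A_2)$. We identify $G'=\GL(A_+)$ with the stabilizer of $A_+$ and $A_-$, a Levi factor of the stabilizer $P=G'U$ of $A_+$. The stabilizer of $x_0$ in $G'$ is $H$.

We use two bases $e_i,e'_i$ of $\mV$. The \emph{first} is $a_i\otimes b_+,\,a_i\otimes b_-$ and the \emph{second} is $a_i\otimes b_1,\,a_i\otimes b_2$. Matrix units are written $M_{ij},M_{ij'}$, etc. In both bases $\omega_0$ pairs $e_i$ only with $e'_{\bar i}$, and the root vectors of $\mathfrak{sp}(\omega_0)$ are
\begin{equation}\label{roots}
M_{ij}-M_{\bar j'\bar i'},\qquad M_{ij'}+M_{\bar j\,\bar i'},\qquad M_{j'i}+M_{\bar i'\bar j},
\end{equation}
with a single term when the two terms coincide.

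For a nilpotent $*$-stable subalgebra $\fa\subset\mathrm{End}(\mV)$, the group $\rU(\fa)=\bU\cap(1+\fa)$ is split unipotent and becomes $1+\fa$ over $E$. If $\zeta^*=-\zeta$ and $\tr(\zeta\fa^2)=0$, then $\ell_\zeta(u)=\tr\zeta(u-1)$ is a homomorphism $\rU(\fa)\to\mathbb G_a$. Orthogonal complements in $\mathrm{End}(\mV)$ refer to the trace form.

\begin{lemma}\label{relevant}
Let $k\supset F$ be a field with separable closure $k_s$. Let $x\in X(k)$, $R=\rU(\fa)$, and let $\zeta$ be as above, defined over $k$. Suppose that over $k_s$ there is a basis in which $\omega_x$ is monomial and $\fa$ is spanned by matrix units. Then the stabilizer $R_x$ is a split unipotent group, generated over $k_s$ by root groups of $\mathrm{Sp}(\omega_x)$. Moreover, either $\ell_\zeta(R_x(k))=k$, or there is $y\in\zeta+\fa^\perp$ over $k_s$ with $\omega_x(yw,w)=0$ for all $w$.
\end{lemma}
\begin{proof}
The diagonal torus of $\mathrm{Sp}(\omega_x)$ normalizes $R_x$ and fixes no non-trivial point of it. So $R_x$ is connected and its Lie algebra $\fa\cap\mathfrak{sp}$ is spanned by root vectors $Y$. Each root group $1+k_sY$ lies in $R_x$. Hence $R_x$ is smooth and is the product of these groups. It is split over $k_s$, hence over $k$.

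The same applies to $\fa^2$. Thus the image of $R_x$ in $\fa/\fa^2$ is the linear image of $\fa\cap\mathfrak{sp}$, and the map onto it is surjective on $k$-points. So $\ell_\zeta(R_x(k))=k$ unless $\zeta\in\fa^\perp+\mathfrak{sp}^\perp$. Finally, $\mathfrak{sp}$ is spanned by the operators $\omega_x(\cdot,w)w$, which identifies $\mathfrak{sp}^\perp$.
\end{proof}

In the second case we call $x$ \emph{relevant} for $(R,\zeta)$. Then $y$ is self-adjoint and $\omega_x(y^iw,w)=0$ for all $i$, so
\begin{equation}\label{cyclic}
\text{every $y$-cyclic subspace is $\omega_x$-isotropic.}
\end{equation}
If a Borel subgroup of $\GL(\mV)$ normalizes $\fa$, Gaussian elimination shows that the hypothesis of the lemma holds for every $x$. The $(R,\psi\circ\ell_\zeta)$-coinvariants of $\cV$ can then be computed on any locally closed $R$-stable subset containing the relevant points \cite[\S6]{BZ}. Likewise only relevant points contribute to the corresponding Fourier coefficient of $\sum_{x\in X(F)}\Phi(xg)$.

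\section{Pull-back computation for Whittaker periods}\label{s:pull}
Put $\xi=\tau\nu\otimes1$. Call $\fa$ \emph{admissible} if it is a nilpotent $*$-stable algebra, spanned by matrix units in one of the two bases, with $\tr(\xi\fa^2)=0$. For $R=\rU(\fa)$ we write $\psi(r)$ for $\psi(\ell_\xi(r))$, and $\cV_R$ for the coinvariants. Since $\omega_0(\xi w,w)=0$, this character is trivial on $R_{x_0}$. Define, globally and locally,
\[
\Theta_R(\Phi)=\int_{[R]}\sum_{x\in X(F)}\Phi(xr)\psi(r)^{-1}dr,\qquad
O_R(\Phi)=\int_{R_{x_0}\backslash R}\Phi(x_0r)\psi(r)^{-1}dr .
\]
Let $\fa_0\subset M_n(\mathrm{End}\,B)$ be the strictly upper triangular matrices, and $R_0=\rU(\fa_0)$. We shall identify $\cV_{R_0}$ with both $\cK'_v$ and $\cK_v$.

\subsection{Root exchange}
Let $\fa,\tilde\fa$ be admissible in the same basis, with groups $R,\widetilde R$. Suppose that $\mathfrak c=\fa\cap\tilde\fa$ contains $(\fa+\tilde\fa)^2$, and put $C=\rU(\mathfrak c)$. Then $\tr\xi[\cdot,\cdot]$ pairs $Y=\fa/\mathfrak c$ with $\widetilde Y=\tilde\fa/\mathfrak c$. Let $\widetilde Y^0\subset\widetilde Y$ be its kernel in $\widetilde Y$.

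\begin{lemma}\label{exchange}
Assume that the pairing has no kernel in $Y$, and that:
\begin{enumerate}
\item[(a)] no point of $X(F_v)$ is relevant for $(\widetilde R,\zeta)$ when $\zeta-\xi$ is orthogonal to $\mathfrak c$ but not to $\widetilde Y^0$;
\item[(b)] the images $L\subset Y$ and $\widetilde L\subset\widetilde Y$ of $\fa\cap\mathfrak{sp}(\omega_0)$ and $\tilde\fa\cap\mathfrak{sp}(\omega_0)$ are the annihilators of each other.
\end{enumerate}
Then $\iota[\Phi]=\int_{C\backslash R}[r\Phi]\psi(r)^{-1}dr$ defines an isomorphism $\cV_R\to\cV_{\widetilde R}$, and likewise for every quotient representation of $\cV$. For almost all $v$ it preserves the class of $\Phi^\circ$. Moreover $\Theta_R=\Theta_{\widetilde R}\circ\bigotimes_v\iota$ and $O_R\doteq O_{\widetilde R}\circ\iota$.
\end{lemma}
\begin{proof}
By (a), the inverse image of $\widetilde Y^0$ in $\widetilde R$ acts on $\cV_C$ by $\psi$. So $\cV_C$ is a representation of a Heisenberg group with polarization $Y\oplus\widetilde Y/\widetilde Y^0$. The first assertion is then the Stone--von Neumann theorem. If $\Phi$ is a $\psi$-eigenvector for a compact open subgroup of $\widetilde R$, the integrand is supported in the annihilator of that subgroup. This gives the assertion on $\Phi^\circ$.

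Fourier expansion along $[C\backslash\widetilde R]$ gives $\Theta_C(\Phi)=\sum_{\gamma\in C(F)\backslash R(F)}\Theta_{\widetilde R}(\gamma\Phi)$. Integrating over $[C\backslash R]$ gives the global identity, as in \cite[Lemma 7.1]{GRS}.

Finally, $O_{\widetilde R}(\iota\Phi)$ is the integral of $O_C(\tilde yy\Phi)\psi(\tilde y)^{-1}\psi(y)^{-1}$ over $\tilde y\in\widetilde Y/\widetilde L$ and $y\in Y$. Translating $y$ by $l\in L$ multiplies the integrand by $\psi$ of the pairing of $\tilde y$ and $l$. By (b) and Fourier inversion, the integral over $L$ and $\widetilde Y/\widetilde L$ is the value at $\tilde y=0$. What remains is $O_R(\Phi)$.
\end{proof}

\subsection{Pull-back to $\GL_n(F)\backslash\GL_n(E)$}\label{s:siegel}
Use the first basis. For $0\le d\le n$, give $e_i$ level $i$ and $e'_j$ level $j+d$. Let $\fa_d$ consist of the operators that lower the level, and put $R_d=\rU(\fa_d)$. Since $\xi$ raises the level by one, $\fa_d$ is admissible.

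Lemma \ref{exchange} applies to $(\fa_d,\fa_{d+1})$ for $d<n$. Indeed, $Y$ consists of the sums $\sum_{j<n-d}y_jM_{j',j+d+1}$ and $\widetilde Y$ of the sums $\sum_{j\le n-d}z_jM_{j+d,j'}$. The pairing is $\pm\tau\sum y_j(z_j-z_{j+1})$, so $\widetilde Y^0$ consists of the constant sequences. By \eqref{roots}, $L$ and $\widetilde L$ consist of the palindromic sequences, which gives (b).

In (a) we may assume that $\zeta=\xi+\sum\zeta_jM_{j',j+d}$ with $\sum\zeta_j\ne0$. This operator raises the level for $\fa_{d+1}$ by one, and $\zeta^{n+d}e_1=\tau^{n+d-1}(\sum\zeta_j)e'_n\neq0$. Hence, for $y\in\zeta+\fa_{d+1}^\perp$, the vectors $y^ie_1$ with $0\le i\le n+d$ are independent. By \eqref{cyclic} there is no relevant point.

We arrive at $R_n=N'U$. For $y\in\xi+\fa_n^\perp$ the cyclic span of $e_1$ is $A_+$. So relevant points lie in the closed subvariety where $A_+$ is $\omega_x$-isotropic. This subvariety is the orbit $x_0P$, and it is a vector bundle over $X'$. Put
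\[
f'_\Phi(g)=|\det g|_E^{-(n-1)/2}\int_{U_{x_0}\backslash U}\Phi(x_0ug)\,du,\qquad g\in G'.
\]
This is left $H$-invariant, because $H$ acts on $U_{x_0}\backslash U$ by the exterior square. We obtain:

\begin{proposition}\label{toGL}
The map $\Phi\mapsto f'_\Phi$ is a $G'$-surjection from the normalized Jacquet module of $\cV$ onto $\cG'_v\otimes|\det|_E^{-1/2}$, and it induces $\cV_{R_n}\simeq\cK'_v$. For almost all $v$ it sends $\Phi^\circ$ to $f_v^{\prime\circ}$. Globally, $\Theta_{R_n}(\Phi)=J'(f'_\Phi)$.
\end{proposition}

\subsection{Pull-back to $\rU(n)$}
Now use the second basis. Let $p$ be a map from $\{1,\dots,n\}$ to itself with $p(j+1)-p(j)\in\{0,1\}$ and $p(\bar j)=\overline{p(j)}$. Let $\fa(p)$ be spanned by
\[
M_{ij},\ M_{i'j'}\ \ (i<j),\qquad M_{ij'}\ \ (i<p(j)),\qquad M_{j'i}\ \ (i>p(j)).
\]
It is admissible, and $\fa(\mathrm{id})=\fa_0$.

Suppose that $p$ is not constant on $[1,\lceil n/2\rceil]$. Let $j$ be minimal with $p(j+1)>p(j)$, and put $i=p(j)$. Define $\tilde p$ by raising $p(j)$ and lowering $p(\bar j)$ by one. For the pair $(\fa(p),\fa(\tilde p))$, the space $Y$ is spanned by $M_{j',i+1}$ and its adjoint, and $\widetilde Y$ by $M_{ij'}$ and its adjoint. The pairing is perfect.

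Start from $p=\mathrm{id}$ and repeat this move. At every stage $p(l)\ge l$ for $l\le\lceil n/2\rceil$. Hence $j\le i$, $p(i+1)>j$ and $p(i)\ge j$. By \eqref{roots} this means that $L=Y$ and $\widetilde L=0$. So Lemma \ref{exchange} applies to each move. The process stops when $p=\lceil n/2\rceil$ on the first half, and we call the resulting group $R_*$.

To describe it, put $r=\lfloor n/2\rfloor$. Give $e_i$ level $i$, and give all of $A_2$ level $(n+1)/2$. Let $\fv$ (resp.\ $\fv_0$) consist of the operators lowering the level by a positive amount (resp.\ by at least $1$). Put
\[
V=\rU(\fv),\qquad V_0=\rU(\fv_0),\qquad V_*=V\cap R_*,\qquad D=V\rtimes G .
\]
Then $R_*=V_*\rtimes N$. For odd $n$ we have $V_0=V_*=V$. For even $n$, $V/\ker(\ell_\xi|_{V_0})$ is a Heisenberg group, polarized by $V_*$.

\begin{lemma}\label{orbit}
The relevant points of $X(k)$ for $(V_0,\xi)$ form the orbit $x_0D(k)$. The stabilizer $D_{x_0}$ is split unipotent, and $R_*=V_0D_{x_0}$.
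\end{lemma}
\begin{proof}
Work over $k_s$. An element of $D_{x_0}$ preserves the filtration by levels and also its $\omega_0$-orthogonal filtration. It acts trivially on their graded pieces, except for the middle ones. As it has determinant one, its image in $\GL(A_2)$ is upper unitriangular. So $D_{x_0}=(VN)_{x_0}$, and the last two assertions follow from Lemma \ref{relevant} and \eqref{roots}.

Let $x$ be relevant, with $y\in\xi+\fv_0^\perp$. The vectors $w_i=\tau^{1-i}y^{i-1}e_1$, $1\le i\le n$, have the form $e_i+(\text{terms of lower level})$. They span a Lagrangian by \eqref{cyclic}. Dually, the form $\tau^{i-n}e_n^*\circ y^{n-i}$ is $e_i^*$ plus coordinates of higher level. Since $y$ is self-adjoint, the common kernel of these $n$ forms is orthogonal to a cyclic subspace of dimension $n$, and so is also Lagrangian. It has a basis $w'_j=e'_j+(\text{terms of lower level})$.

The map $u\colon e_i\mapsto w_i$, $e'_j\mapsto w'_j$ lies in $V$, and $A_1,A_2$ are Lagrangian for $\omega_{xu}$. Hence $xu\in x_0G$. The stabilizer is split unipotent, so $x\in x_0D(k)$.
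\end{proof}

Let $\omega=\ind_{V_*}^V\psi$. For odd $n$ this is a character, and we let $G$ act trivially. For even $n$ we extend $\omega$ to $D$ as the Weil representation. In it, an element $g\in G$ that preserves $\langle e'_1,\dots,e'_r\rangle$ and induces $g_0$ there acts by
\begin{equation}\label{weil}
(\omega(g)\mathsf v)(u)=\mu(\det g_0)|\det g_0|_E^{1/2}\,\mathsf v(g^{-1}ug).
\end{equation}

We recall why this extension exists, also in characteristic two. At a split place $G=\GL_n$ normalizes a polarization, and the construction is immediate. At a non-split place the case $r=1$ is \cite[Proposition 1.3]{JL}, extended to the diagonal torus by \eqref{weil}. Tensor products give the action of $\mathfrak S_r\ltimes\rU(1,1)^r$, which contains the normalizer of the torus. Consider the parabolic subgroup with Levi factor $(E_v^\times)^{r-1}\times\rU(1,1)$. The operators of the Levi factor normalize those of the unipotent radical up to a character. This character is invariant under the center of the Levi factor, hence trivial. The other parabolic subgroups of semisimple rank one are covered by \eqref{weil}. By Tits' theorem \cite[II.1.7]{Se}, $G$ is the amalgam of these groups, so the actions glue.

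Globally, $\theta(\mathsf v)=\sum_{V_*(F)\backslash V(F)}\mathsf v(\gamma)$ spans the $V(F)$-invariant functionals on $\omega$. It is invariant under the rational elements in \eqref{weil}, whose conjugates generate $G(F)$. So it is $D(F)$-invariant.

For $\Phi\in\cV$ and $h\in D$ put $F_\Phi(h)=O_{R_*}(h\Phi)$. By Lemma \ref{orbit}, $\Phi\mapsto F_\Phi$ identifies $\cV_{V_0}$ with $\ind_{R_*}^D\psi$. For $g\in G$, the function $u\mapsto F_\Phi(ug)$ on $V$ is a vector of $\omega$. Put
\[
\widetilde F_\Phi(g)=\omega(g)^{-1}F_\Phi(\,\cdot\,g),\qquad f_\Phi(g)=\widetilde F_\Phi(g)(1).
\]

\begin{proposition}\label{toU}
The map $\Phi\mapsto\widetilde F_\Phi$ is a $D$-isomorphism $\cV_{V_0}\simeq\cG_v\otimes\omega$, and $\Phi\mapsto f_\Phi$ induces $\cV_{R_*}\simeq\cK_v$. For almost all $v$ we have $f_{\Phi^\circ}=f_v^\circ$. Globally, $\Theta_{R_*}(\Phi)=J(f_\Phi)$.
\end{proposition}
\begin{proof}
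The first assertion is induction in stages. The second follows because the $V_*$-coinvariants of $\omega$ are given by evaluation at $1$, which is $N$-invariant.

By Lemma \ref{orbit}, for $u\in V(\mA)$ and $g\in G(\mA)$,
\[
\Theta_{V_0}(ug\Phi)=\sum_{\gamma\in R_*(F)\backslash D(F)}F_\Phi(\gamma ug)=\sum_{\gamma\in N(F)\backslash G(F)}\theta\big(\omega(ug)\widetilde F_\Phi(\gamma g)\big).
\]
Integrating over $[V_*]$ and $[N]$ gives the last assertion.

For almost all $v$, the $V(\mathcal O_v)$-fixed vectors of $\omega$ form a line fixed by $G(\mathcal O_v)$. So $f=f_{\Phi^\circ}$ is spherical. Suppose that $f(t)\ne0$ with $t=\mathrm{diag}(t_1,\dots,t_n)$. Then every $t_i/t_{i+1}$ is integral, as for any spherical Whittaker function. Also some point $x=x_0ut$ with $u\in V$ is integral. Since $\omega_x(e_1,e'_n)=t_n$, all $t_i$ are integral. As $t$ is unitary, $t\in G(\mathcal O_v)$.

Finally, orbits of unipotent groups on affine varieties are closed. So $D_{x_0}\backslash R_*\to X$ is a closed immersion, also over $\mathcal O_v$ for almost all $v$. Hence $f(1)=O_{R_*}(\Phi^\circ)=1$.
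\end{proof}

\subsection{The matching}
We say that $f$ and $f'$ \emph{match} if their classes correspond under
\[
\cK_v\simeq\cV_{R_*}\simeq\cV_{R_0}\simeq\cV_{R_n}\simeq\cK'_v .
\]
We have proved Theorem \ref{main3}\,(2) and the first half of (1). The second half is the next lemma. We write $\widehat T$ for the Satake transform.

\begin{lemma}\label{hecke}
For almost all split $v$ the following holds. If $T$ is in the spherical Hecke algebra of $G'(F_v)$, then $Tf_v^{\prime\circ}$ matches $T^Gf_v^\circ$, where $\widehat{T^G}(\pi)=\widehat T(\mathrm{BC}(\pi)\otimes\mu)$.
\end{lemma}
\begin{proof}
Choose a place $w$ above $v$, so that $\bU=\GL_{2n}$, $G=\GL_n$ and $X'=\GL_n$. The irreducible quotients of $\cG'_v$ are the $\sigma\otimes\sigma^\vee$. Choose $z$ in the Bernstein center of $\bU$ whose value on $\sigma|\cdot|^{-1/2}\times\sigma|\cdot|^{1/2}$ is $\widehat T(\sigma\otimes\sigma^\vee)$ for all unramified $\sigma$. This is possible, as one sees on power sums. The maps $\iota$ commute with $z$, and $f'_{z\Phi^\circ}=Tf_v^{\prime\circ}$ by Proposition \ref{toGL}. By Proposition \ref{toU}, $z$ acts on $\cG_v$ by a $G$-endomorphism, hence on each irreducible quotient by a scalar. We compute this scalar.

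For $r+1\le i\le n$, let $V^{(i)}$ be the group whose algebra is spanned by the $M_{jl}$ ($j<l$), $M_{lj'}$ ($l<i$) and $M_{j'l}$ ($l>i$). It is normalized by $G$. The group $V^{(r+1)}$ is $V$ for odd $n$, and a polarization for even $n$. Evaluating \eqref{weil} on the torus gives
\[
\cV_{V^{(r+1)}}\simeq\cG_v\otimes\mu_w|\det|^{(n-1)/2-r}.
\]
Exchanging the $M_{j',i+1}$ for the $M_{ij'}$ gives $\cV_{V^{(i)}}\simeq\cV_{V^{(i+1)}}\otimes|\det|$.

At a split place, $(A_1,A_2)$ is conjugate to $(A_+,A_-)$ under $\mathrm{Sp}(\omega_0)$. Apply Proposition \ref{toGL}, followed by the Whittaker functional on the first factor. For generic unramified $\sigma$ this gives a surjection $\cV_{V^{(n)}}\to\sigma\otimes|\det|^{-(n-1)/2}$, on whose target $z$ acts by $\widehat T(\sigma\otimes\sigma^\vee)$. The powers of $|\det|$ cancel. So $z$ acts by this scalar on the quotient $\sigma\otimes\mu_w^{-1}$ of $\cG_v$. These quotients separate the spherical vectors of $\cG_v$, so $f_{z\Phi^\circ}=T^Gf_v^\circ$.
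\end{proof}

\section{The local identity}\label{s:local}
Fix a place $v$. In this section we prove the following.

\begin{proposition}\label{local}
Let $\Sigma$ be a distinguished tempered representation of $G'$.
\begin{enumerate}
\item The functional $f\mapsto J'_\Sigma(f')$, where $f'$ matches $f$, factors through a quotient representation of $\cG_v$ whose space of Whittaker functionals has dimension at most one.
\item If $\pi$ is unitary generic and $J_\pi(f)=\kappa J'_\Sigma(f')$ for all matching pairs, then $\kappa\doteq1$.
\end{enumerate}
\end{proposition}

\subsection{Howe vectors}
Let $\varpi$ be a uniformizer of $F_v$. Fix a submultiplicative ultrametric $F_v$-norm on $\mathrm{End}(B_v)$, and extend it to $M_n(\mathrm{End}\,B_v)$ by the maximum of the entries. The element $d_m=\mathrm{diag}(\varpi^{m(2i-n-1)})\otimes1$ of $\bU$ fixes $x_0$ and normalizes all the groups introduced above. It satisfies $d_m^{-1}\xi d_m=\varpi^{-2m}\xi$.

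For a smooth subgroup $Q\subset\bU$ normalized by the $d_m$, let $Q_m(c)$ be the set of
\[
g=1+\varpi^md_mYd_m^{-1}\in Q\qquad\text{with }\|Y\|\le c .
\]
We call $Y$ the coordinate of $g$. Throughout, $c$ denotes small constants and $C$ large ones. They do not depend on $m$, and all statements are made for $m$ large in terms of them.

The $Q_m(c)$ are compact groups. Coordinates identify $Q_m(C)/Q_m(c)$ with the corresponding quotient of balls in $\mathrm{Lie}\,Q$. Haar measure corresponds to the measure of $\mathrm{Lie}\,Q$ in the variable $\varpi^md_mYd_m^{-1}$.

Put $\chi(g)=\psi(\Tr(\alpha\tr\xi(g-1)))$. It equals $\psi$ on the admissible groups, and $1$ on block lower triangular matrices. For $g,g'\in\bU_m(C)$, the commutator $[g,g']$ lies in $\bU_m(c)$, and
\begin{equation}\label{comm}
\chi(gg')=\chi(g)\chi(g')\psi(\Tr(\alpha\tr\xi YY')),\qquad \chi([g,g'])=\psi(\tr\xi[Y,Y']).
\end{equation}
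In the second formula $Y,Y'$ are replaced by nearby elements of $\mathrm{Lie}\,\bU$. The form $\tr\xi[Y,Y']$ is unchanged by $Y\mapsto\varpi^md_mYd_m^{-1}$, so the constants in Fourier inversion for it do not depend on $m$.

By \eqref{comm}, $\chi$ is a character of $\bU_m(c)$. A \emph{Howe vector} in a representation of $Q$ is a sequence, indexed by $m$, of $(Q_m(c),\chi)$-eigenvectors for some $c$. We omit the index. A Howe vector in a space of functions is \emph{concentrated} if it is supported in the $Q_m(C)$-orbit of the base point for some $C$. Both notions are stable under translation by $Q_m(C)$.

From now on $Q$ is $G$ or $G'$. Let $N_Q$ be $N$ or $N'$, let $\overline B$ be the lower triangular Borel subgroup, and let $Z_Q\subset\overline B$ be the centralizer of $\xi$. We have $Q_m(c)=N_{Q,m}(c)\overline B_m(c)$. As $m$ grows, the first factor exhausts $N_Q$ and the second shrinks to $1$. So averaging a fixed vector over $N_{Q,m}(c)$ against $\psi^{-1}$ produces a Howe vector.

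\begin{lemma}\label{intertwine}
Let $\mathsf v,\mathsf v'$ be Howe vectors in two representations of $Q$ with an invariant sesquilinear pairing. There is $C$ such that $\langle u\mathsf v,\mathsf v'\rangle=0$ for $u\in N_Q\setminus N_{Q,m}(C)$.
\end{lemma}
\begin{proof}
Conjugate everything by $d_m^{-1}$. The Cayley map $Y\mapsto(1+\alpha Y)(1-\bar\alpha Y)^{-1}$ commutes with conjugation. It identifies our compact group with the ball $\Lambda\subset\mathrm{Lie}\,Q$ of radius $c|\varpi|^m$, and the character with $Y\mapsto\psi(\varpi^{-2m}\tr\xi Y)$.

If the pairing is non-zero, this character and its conjugate by $u$ agree on $\Lambda\cap u^{-1}\Lambda u$. The trace form on $\mathrm{Lie}\,Q$ is non-degenerate. Passing to dual lattices, we get $uy=y'u$ for operators $y,y'=\tau\nu+O(|\varpi|^m)$ on $A_v$. Since $ua_1=a_1$, we have $uy^ia_1=y'^ia_1$ for all $i$. Hence $u=1+O(|\varpi|^m)$.
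\end{proof}

In particular the integrals \eqref{norm} stabilize in any characteristic.

\begin{lemma}\label{mirabolic}
Let $W\in\ind_{N'}^{P'}\psi_{N'}$. Then $\beta_W$ has compact support on $P_H\backslash P'$, and $\int_{N_H\backslash N'}\beta_W(u)\psi(u)^{-1}du\doteq W(1)$.
\end{lemma}
\begin{proof}
This is the familiar local unfolding, proved by induction on $n$. Let $\beta'$ be the function on $\GL_{n-1}(E_v)$ attached in the same way to $W|\det|_E^{-1/2}$. By induction it has compact support modulo the mirabolic subgroup of $\GL_{n-1}(F_v)$. For $g\in\GL_{n-1}(E_v)$ and $u$ in the unipotent radical $E_v^{n-1}$ of $P'$,
\[
\beta_W(ug)\doteq|\det g|_E^{1/2}\int_{F_v^{n-1}}\beta'(h_xg)\,\psi(\Tr(\tau xu))\,dx,
\]
where $h_x\in\GL_{n-1}(F_v)$ has last row $x$. This Fourier transform has compact support in $u$ modulo $F_v^{n-1}$. Fourier inversion reduces the identity to the case $n-1$.
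\end{proof}

Put $L=N$ if $Q=G$, and $L=H$ if $Q=G'$. For $f$ in $\cG_v$ or $\cG'_v$ put
\[
\epsilon(f)=\int_{(L\cap N_Q)\backslash N_Q}f(u)\psi(u)^{-1}du .
\]
For $Q=G$ this is $f(1)$.

\begin{lemma}\label{universal}
Let $\mathcal J$ be $J_\pi$ or $J'_\Sigma$, and let $f$ be a concentrated Howe vector. For every sufficiently large $C$,
\[
\mathcal J(f)\doteq\int_{(L\cap Z_Q)_m(C)\backslash Z_{Q,m}(C)}\epsilon(zf)\,dz .
\]
\end{lemma}
\begin{proof}
Fix a Whittaker function $W$ with $W(1)=1$. If $Q=G$, put $\mathsf b=W$. If $Q=G'$, choose $W$ with $W|_{P'}$ compactly supported modulo $N'$, and put $\mathsf b=\beta_W$. By Lemma \ref{mirabolic}, in both cases $\mathsf b|_{N_Q}$ is supported in $(L\cap N_Q)N_0$ for a fixed compact group $N_0$, and $\epsilon(\mathsf b)\doteq1$.

Let $f_1$ be any concentrated Howe vector. For $b\in\overline B_m(C)$ we have $\mathsf b(ub)=\mathsf b(u)$ for all $u\in N_Q$. By \eqref{comm}, $f_1(ub)=\psi(u)f_1(b)$ for $u\in N_0$. The groups $Q_m(C)$ and $L_m(C)$ factor into their upper and lower triangular parts. Therefore
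\begin{equation}\label{pair}
\langle f_1,\mathsf b\rangle:=\int_{L\backslash Q}f_1\overline{\mathsf b}\doteq\int_{(L\cap\overline B)_m(C)\backslash\overline B_m(C)}f_1(b)\,db .
\end{equation}

By \eqref{norm}, $\mathcal J(f)=\int^{st}_{N_Q}\langle uf,\mathsf b\rangle\psi(u)^{-1}du$. Averaging $W$ over $N_{Q,m}(c)$ does not change the integral over any larger group. So by Lemma \ref{intertwine} we may integrate over $N_{Q,m}(C)$. Apply \eqref{pair} to the resulting average of $f$, and use \eqref{comm}:
\[
\mathcal J(f)\doteq\int_{(L\cap\overline B)_m(C)\backslash\overline B_m(C)}\int_{N_{Q,m}(C)}f(ub)\,\psi(u)^{-1}\psi(\tr\xi[Y_b,Y_u])\,du\,db .
\]
Here $Y_b,Y_u$ are the coordinates. The function $f(ub)\psi(u)^{-1}$ is left invariant under $L\cap N_Q$. Modulo $L$, its support and its scale of constancy in the coordinates do not depend on $C$.

Consider the pairing $\tr\xi[\cdot,\cdot]$ between $\mathrm{Lie}\,\overline B/\mathrm{Lie}(L\cap\overline B)$ and $\mathrm{Lie}(L\cap N_Q)$. In both cases it is a form of the pairing $\tr\nu[\cdot,\cdot]$ between lower triangular and strictly upper triangular matrices. Its kernel on the first space is the image of $\mathrm{Lie}\,Z_Q$, of dimension $n$, and so it has no kernel on the second. Fourier inversion in the variable $L\cap N_Q$ now gives the lemma.
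\end{proof}

\subsection{Proof of Proposition \ref{local}}
(1) Proposition \ref{toGL}, the projection $\cG'_v\to\Sigma$ and Frobenius reciprocity give a map
\[
\cV\longrightarrow\mathrm{Ind}_P^{\bU}\big(\Sigma|\det|_E^{-1/2}\big).
\]
Let $\mathcal E$ be its image. Then $J'_\Sigma$ factors through $\mathcal E_{R_n}$. This space is a quotient of $\cK'_v$. So the central subgroup $F_v^\times\subset G'$ acts on it, after normalization, by $|\det|_E^{-1/2}$.

Since $\Sigma$ is tempered, the geometric lemma and Casselman's criterion show that only one piece of the Jacquet module of the induced representation has this exponent, namely $\Sigma|\det|_E^{-1/2}$. All other pieces have larger exponent. Hence $\dim\mathcal E_{R_n}\le1$. By Lemma \ref{exchange}, $\dim\mathcal E_{R_*}\le1$. By Proposition \ref{toU}, $\mathcal E_{V_0}=\mathcal D\otimes\omega$ for a quotient $\mathcal D$ of $\cG_v$, and $\mathcal D$ has the required properties.

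(2) We evaluate both sides on one matching pair.

\emph{The test function.} The orbits of $x_0$ under $R_0$, $P$ and $D$ are locally closed submanifolds, and the orbit maps are submersions onto them. Conjugating by $d_m$, we get for each of these groups $Q_1$
\begin{equation}\label{subm}
x_0Q_1\cap x_0\bU_m(C)\subset x_0Q_{1,m}(C').
\end{equation}

Since $\xi\perp\mathfrak{sp}(\omega_0)$, the function $\tr\xi(g-1)$ vanishes to second order at $1$ on $\bU_{x_0}$. So $x_0g\mapsto\chi(g)$ is well defined on $x_0\bU_m(c_0)$ for small $c_0$. Let $\Phi$ be its restriction to $x_0\bU_m(c)$, extended by zero, where $c$ is much smaller than $c_0$.

The map $(r,z)\mapsto x_0rz$ on $(R_{0,x_0}\backslash R_0)\times Z_G$ is an immersion at the origin, because its two factors involve different weights of $d_m$ and $\mathrm{Lie}\,G\cap\mathfrak{sp}(\omega_0)=0$. Suppose that $\Phi(x_0rz)\ne0$ with $z\in Z_{G,m}(C)$. By \eqref{subm} and the immersion property, $z$ and a representative of $r$ lie in $\bU_m(c_0)$. Then $\Phi(x_0rz)=\psi(r)$. Hence
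\begin{equation}\label{positive}
\mathcal I=\int_{Z_{G,m}(C)}O_{R_0}(z\Phi)\,dz
\end{equation}
is positive and does not depend on $C$.

\emph{Root exchange.} Let $z\in\bU_m(C)$ commute with $\xi$. By \eqref{comm}, $z\Phi$ is again a $(\bU_m(c),\chi)$-eigenvector, and $zg\Phi=gz\Phi$ for all $g\in\bU_m(C')$.

By the support statement in the proof of Lemma \ref{exchange}, each $\iota$ is given on such eigenvectors by an integral over a fixed group $R_m(C')$. Composing these integrals, we get operators $\mathcal A$ and $\mathcal A'$ that realize $\cV_{R_0}\to\cV_{R_*}$ and $\cV_{R_0}\to\cV_{R_n}$ on all the $z\Phi$. They are combinations of translations by $\bU_m(C')$, so they commute with $z$ on $\Phi$. Therefore
\begin{equation}\label{track}
O_{R_*}(z\mathcal A\Phi)\doteq O_{R_0}(z\Phi)\doteq O_{R_n}(z\mathcal A'\Phi).
\end{equation}
The functions $f=f_{\mathcal A\Phi}$ and $f'=f'_{\mathcal A'\Phi}$ match.

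\emph{The two ends.} By \eqref{subm}, $f'$ is a concentrated Howe vector. For $z\in Z_{G',m}(C)$ we have $\epsilon(zf')\doteq O_{R_n}(z\mathcal A'\Phi)$.

Next we claim that $G_m(C)$ fixes every Howe vector $\mathsf v$ for $V$ in $\omega$. Such a vector is supported in $V_*V_m(C')$. The pairing in \eqref{comm} vanishes between $\mathrm{Lie}\,G$ and $\fv$. So \eqref{weil} shows that $N_m(C)$ fixes $\mathsf v$. The same argument with the opposite polarization applies to $\overline B_m(C)$, which proves the claim.

Consequently $f=F_{\mathcal A\Phi}$ on $G_m(C)$. With \eqref{subm}, this shows that $f$ is a concentrated Howe vector, and that $\epsilon(zf)=O_{R_*}(z\mathcal A\Phi)$ for $z\in Z_{G,m}(C)$.

\emph{Comparison.} By \eqref{subm} and \eqref{comm}, $O_{R_0}(z\Phi)$ is an integral of $\Phi(x_0rz)=\Phi(x_0zr)$ over $r\in R_{0,m}(C')$. So it depends only on $x_0z$.

The centralizer of $\xi$ in $\GL(\mV)$ is $\GL_2(E[\nu])$, and the point $x_0z$ depends only on the determinant of $z$ over $E[\nu]$. For $z\in Z_G$ this determinant is $z$. For $z'\in Z_{G'}=E[\nu]^\times$ it is $z'/\bar z'$. The map $z'\mapsto z'/\bar z'$ is an $F$-isomorphism $(H\cap Z_{G'})\backslash Z_{G'}\to Z_G$ commuting with $d_m$.

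Lemma \ref{universal} and \eqref{track} now give $J_\pi(f)\doteq\mathcal I\doteq J'_\Sigma(f')$. By \eqref{positive}, $\kappa\doteq1$. \qed

\section{Ichino--Ikeda type formula for $\rU(n)$ over function fields}\label{s:U}
Fix $\Pi$ as in \eqref{bc}, and put $\Sigma=\Pi\otimes\mu=\boxplus\Sigma_i$. Then $L(s,\Sigma_i,\As^+)$ has a pole at $s=1$.

We use L.~Lafforgue's theorem \cite{LL} in the following form. Unitary cuspidal representations of general linear groups are tempered at all places. Their Rankin--Selberg and Asai $L$-functions are rational, with no zeros and at most simple poles on $\mathrm{Re}\,s=1$. A star denotes the leading Laurent coefficient.

Let $S$ be large, and let $\mathcal H$ be the spherical Hecke algebra of $G'$ at the split places outside $S$. Test functions are basic outside $S$. On $G(\mA)$ and $H(\mA)$ we use our local measures at $S$, and give volume one to the integral points elsewhere.

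\begin{proposition}\label{spectral}
Every $\Sigma_v$ is distinguished. For each $f'$ there is $T_0\in\mathcal H$ with $\widehat T_0(\Sigma)=1$ such that, for all $T\in\mathcal H$,
\[
J'(TT_0f')=\widehat T(\Sigma)\,\frac{2^{-k}}{L^S(1,\Sigma,\As^-)}\,J'_{\Sigma_S}(f'_S).
\]
\end{proposition}
\begin{proof}
Write $f'(g)=\int_{H(\mA)}\tilde f(hg)\,dh$, and put $\mathsf w(g)=\int_{N'(\mA)}\tilde f(g^{-1}u)\psi(u)^{-1}du$. Then $J'(f')$ is the integral over $[H]$ of the Poincar\'e series $\sum_{N'(F)\backslash G'(F)}\mathsf w(\gamma g)$, which has compact support in $[G']$. Let $\mathsf P$ be the series attached to $TT_0f'$, and $W_{\mathsf P}$ its $\psi_{N'}^{-1}$-Whittaker function. Applying $T$ to $f'$ multiplies the component at $\sigma$ by $\widehat T(\sigma^\vee)$. We choose $T_0$ as a product of several operators.

\emph{Separation.} Two isobaric sums of unitary cuspidal representations with the same character of $\mathcal H$ are equal. Indeed, the inert places contribute a convergent Euler product near $s=1$, so the usual comparison of poles of Rankin--Selberg $L$-functions applies.

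Now let $\Omega$ be a coset of a compact torus of unramified twists of a cuspidal datum, not containing $\Sigma$. Its complexification is finite over $\mathrm{Spec}\,\mathcal H$, so it has closed image. The non-unitary points have non-tempered Satake parameters, so the image does not contain the character of $\Sigma$. Hence some element of $\mathcal H$ vanishes on $\Omega$ and equals $1$ at $\Sigma$.

\emph{Unfolding.} Let $\mathbf e=(0,\dots,0,1)$. Let $\Psi$ be the characteristic function of the set of vectors in $\mA^n$ that are integral outside $S$ and sufficiently close to $\mathbf e$ at $S$. By Poisson summation,
\[
\widehat\Psi(0)\int_{[H]}\mathsf P=\lim_{z\in\mA^\times,\ |z|\to0}\int_{P_H(F)\backslash H(\mA)}\mathsf P(h)\Psi(\mathbf ezh)|\det zh|\,dh .
\]
We unfold column by column, as in \cite{Fl1}. All integrals converge absolutely, because $\mathsf P$ is bounded and $|\det|$ takes finitely many values on its support.

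The trivial character in column $j+1$ leaves an extra term, for $1\le j<n$. Its inner integral is the integral over $[\GL_j]$, against $|\det|$, of a Fourier coefficient of the normalized constant term of type $(j,n-j)$. At a split place $v\notin S$, this is a functional on the normalized Jacquet module on which the scalar $\varpi\in\GL_j(F_v)$ acts by $q_v^j$. On the unramified block, this element is killed by a monic polynomial over the Hecke algebra whose roots are products of Satake parameters. The value of that polynomial at $q_v^j$ therefore kills the extra term. By temperedness it does not vanish at $\Sigma^\vee$. Including these operators in $T_0$, we get
\begin{equation}\label{unfold}
\widehat\Psi(0)J'(TT_0f')=\lim_{|z|\to0}\int_{N_H(\mA)\backslash H(\mA)}W_{\mathsf P}(h)\Psi(\mathbf ezh)|\det zh|\,dh .
\end{equation}

\emph{Spectral expansion.} Residual representations of general linear groups are not generic. So the spectral decomposition \cite{MW2} gives
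\begin{equation}\label{expand}
W_{\mathsf P}=\int\widehat{TT_0}(\sigma^\vee)\,\frac{\mathsf w_\sigma\otimes W_\sigma^{\circ,S}}{L^{S,*}(1,\sigma\times\sigma^\vee)}\,d\sigma .
\end{equation}
Here $\sigma$ runs over finitely many families of isobaric sums $\boxplus\sigma_i|\det|_E^{\lambda_i}$, with $\lambda_i$ imaginary. At multiplicity free points $d\sigma=\prod d\lambda_i/2\pi\sqrt{-1}$. The function $W_\sigma^{\circ,S}$ is the normalized spherical Whittaker function. Finally $\mathsf w_\sigma=\sum_W\langle\mathsf w_S,W\rangle W$, summed over a basis of $\sigma_S$ that is orthonormal for \eqref{norm}.

The denominator arises as follows. The split case of Lemma \ref{mirabolic} says that, for general linear groups, \eqref{norm} is the inner product given by integration over the mirabolic subgroup. So for Tamagawa measures the Rankin--Selberg method expresses the Petersson norm on $\sigma_i$ as $L^{S,*}(1,\sigma_i\times\sigma_i^\vee)$ times this norm, divided by the zeta values that normalize the measure. The Jacquet integral preserves \eqref{norm}, by Fubini's theorem for sections supported in the open cell \cite[\S2]{LM}. The Whittaker function of an Eisenstein series is the Jacquet integral at $S$ divided by $\prod_{i<j}L^S(1,\sigma_i\times\sigma_j^\vee)$. The zeta values cancel against those in the pairing with the Poincar\'e series.

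\emph{Residues.} By separation, we let $T_0$ kill every family except that of $\sigma_\lambda=\boxplus\Sigma_i^\vee|\det|_E^{\lambda_i}$. Shift all $\lambda_i$ simultaneously to a small positive real part, and insert \eqref{expand} in \eqref{unfold}. At $S$ the integral over $h$ gives $\widehat\Psi(0)\beta(\mathsf w_{\sigma_\lambda})$, by the choice of $\Psi$. This is holomorphic near the unitary axis, by the standard bounds for tempered Whittaker functions. Outside $S$ it gives the Asai $L$-function \cite{Fl1}. So $J'(TT_0f')$ is the limit of
\[
\int\omega_{\sigma_\lambda}(z)^{-1}\,\widehat{TT_0}(\sigma_\lambda^\vee)\,\frac{L^S(1,\sigma_\lambda,\As^+)}{L^{S,*}(1,\sigma_\lambda\times\sigma_\lambda^\vee)}\,\beta(\mathsf w_{\sigma_\lambda})\,d\sigma_\lambda,
\]
where $\omega_\sigma$ is the central character and
\[
L^S(1,\sigma_\lambda,\As^+)=\prod_iL^S(1+2\lambda_i,\Sigma_i,\As^+)\prod_{i<j}L^S(1+\lambda_i+\lambda_j,\Sigma_i^\vee\times\Sigma_j).
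\]

The $\Sigma_i$ are distinct, so the polar divisors of the second product avoid the points where $\sigma_\lambda\simeq\Sigma^\vee$. We let $T_0$ vanish on those that meet the unitary axis. We also let it vanish at the finitely many unitary points with $\sigma_\lambda\not\simeq\Sigma^\vee$ at which all $k$ Asai factors have a pole.

Now move each $\lambda_i$ to a small negative real part. We have $|\omega_{\sigma_\lambda}(z)|^{-1}=|z|^{-2\sum n_i\mathrm{Re}\lambda_i}$. So every term tends to zero except the $k$-fold residues at the points with $\sigma_\lambda\simeq\Sigma^\vee$. These residues are equal, and their number is the degree of $\lambda\mapsto\sigma_\lambda$. Each variable contributes a factor $1/2$. Since $L(s,\Sigma\times\Sigma^\vee)=L(s,\Sigma,\As^+)L(s,\Sigma,\As^-)$, we get
\[
J'(TT_0f')=\lim_{|z|\to0}\omega_\Sigma(z)\,\widehat T(\Sigma)\,\frac{2^{-k}}{L^S(1,\Sigma,\As^-)}\,\beta(\mathsf w_{\Sigma^\vee}).
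\]

The existence of the limit forces $\omega_\Sigma=1$ on $\mA^\times$. The left side is unchanged when $\mathsf w$ is translated by $H(F_S)$, and one $T_0$ can serve for both functions. Hence $\beta$ is $H(F_S)$-invariant. Then $\beta(\mathsf w_{\Sigma^\vee})=J'_{\Sigma_S}(f'_S)$ by the definitions.
\end{proof}

\begin{theorem}\label{Un}
For every $\Pi$ as in \eqref{bc}, exactly one member $\pi$ of the generic spectrum of $\rU(n)$ has base change $\Pi$. It satisfies $m(\pi)=2^{1-k}$ and Theorem \ref{main3}\,\textup{(3)}.
\end{theorem}
\begin{proof}
Let $f$ match $f'$. At a fixed level, $\cW$ is continuous on $L^2([G])$. By the spectral theorem, $T\mapsto J(T^Gf)$ is given by a measure on the characters of $\mathcal H$. By Theorem \ref{main3}\,(1), (2) and Proposition \ref{spectral}, its mass at the character of $\Sigma$ is $2^{-k}J'_{\Sigma_S}(f'_S)/L^S(1,\Sigma,\As^-)$.

The continuous spectrum has no point masses, and residual representations have non-tempered Satake parameters. Therefore
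\begin{equation}\label{compare}
\sum_\pi\kappa_\pi J_{\pi_S}(f_S)=\frac{2^{-k}}{L^S(1,\Sigma,\As^-)}J'_{\Sigma_S}(f'_S).
\end{equation}
Here $\pi$ runs over the members of the generic spectrum that are unramified outside $S$ and lift to $\Pi$ at the split places outside $S$. The number $\kappa_\pi>0$ is the ratio of $|\cW(\varphi)|^2$ to the stable integral of the matrix coefficient of $\varphi$ in $L^2([G])$.

The right side is not identically zero, so some $\pi$ occurs. Its base change is $\Pi$, by separation. By Proposition \ref{local}\,(1), the left side vanishes on the kernel of a map $\cG_S\to\mathcal D$, where $\mathcal D$ has at most one Whittaker functional up to scalars. The image of this kernel in the direct sum of the distinct $\pi_S$ is a sum of some of them. Since all $\kappa_\pi>0$, that image is zero. So $\mathcal D$ maps onto the direct sum, and only one $\pi_S$ occurs. As $S$ can be enlarged, $\pi$ is unique.

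Now \eqref{compare} shows that $J_{\pi_v}$ and $J'_{\Sigma_v}$ are proportional for each $v\in S$. Proposition \ref{local}\,(2) gives Theorem \ref{main3}\,(3), and hence $\kappa_\pi=2^{-k}/L^S(1,\Sigma,\As^-)$.

The Tamagawa number of $\rU(n)$ is $2$, so $[G]$ has volume $2L^S(1,\eta)\Delta^S$. Also $L^S(s,\Sigma,\As^-)=L^S(s,\eta)L^S(s,\pi,\mathrm{Ad})$. Thus $m(\pi)=2^{1-k}$.
\end{proof}

The Rankin--Selberg computation after \eqref{expand} gives $m(\pi)=1$ for $\GL(n)$. Together with \cite{LM,Mo}, this proves Theorem \ref{main1}\,(1).

\section{Proof of Theorem \ref{main1} and Theorem \ref{main2}}\label{s:proof}
Let $F$ be any global field and $G$ a quasi-split group of type A. We first justify \eqref{present}. The adjoint group is $G_{\rm ad}=\widetilde G_0/Z$, where $\widetilde G_0$ is a product of Weil restrictions of groups $\GL(n)$ and $\GU(n)$, and its center $Z$ is an induced torus. Put $G^\sharp=\widetilde G_0\times_{G_{\rm ad}}G$. This is an extension of $G$ by $Z$, with derived group $G_{\rm sc}$. Embed the torus $G^\sharp/G_{\rm sc}$ in an induced torus $T$, and take $\widetilde G=\widetilde G_0\times T$.

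Since $[G]=[G^\sharp]/Z(\mA)$, pull-back to $G^\sharp$ does not change \eqref{formula}. The adjoint $L$-function depends only on the pull-back to $G_{\rm sc}$. So it is finite and non-zero at $s=1$ in all our cases.

\subsection{Restriction}
The next lemma is a version, for the generic spectrum, of the restriction argument in \cite[\S3]{LM}.

\begin{lemma}\label{restrict}
Let $G_1\subset G_2$ be quasi-split groups of type A with the same derived group. Let $\fX$ be the dual group of $G_2(\mA)/G_2(F)G_1(\mA)$. For $\pi_1$ in the generic spectrum of $G_1$,
\[
m(\pi_1)=\sum_{\pi_2}m(\pi_2)/|\fX_{\pi_2}|,
\]
summed over the $\fX$-orbits in the generic spectrum of $G_2$ whose restriction contains $\pi_1$. Different orbits give orthogonal cuspidal realizations of $\pi_1$.
\end{lemma}
\begin{proof}
Choose a lattice or vector group $\Xi$ in the adelic split center of $G_2$ that maps isomorphically onto a closed cocompact subgroup of $G_2(\mA)/G_2(F)G_1(\mA)$. After twisting, we need only consider $\Xi$-invariant forms, with a fixed character of the split center of $G_1$. Fourier inversion on the compact quotient gives
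\[
(\varphi|_{G_1},\varphi'|_{G_1})=\sum_{\kappa\in\fX,\ \kappa|_\Xi=1}(\kappa\varphi,\varphi').
\]

The generic spectrum is multiplicity free and stable under twisting. So $\kappa V_{\pi_2}$ equals $V_{\pi_2}$ for $\kappa\in\fX_{\pi_2}$, and is orthogonal to it otherwise. In the same way, restrictions coming from different orbits are orthogonal.

Take stable integrals, which are compatible with restriction (see \cite[\S3]{LM} for the archimedean places), and use $\cW(\kappa\varphi)=\cW(\varphi)$. We find that \eqref{formula} holds on $V_{\pi_2}|_{G_1}$ with the constant $m(\pi_2)/|\fX_{\pi_2}|$. By uniqueness of Whittaker functionals, this space has exactly one $\psi_N$-generic constituent.

Let $\mathcal N$ be the space of cusp forms on $G_1$ orthogonal to all these restrictions. It is stable under $G^+=\Xi G_2(F)G_1(\mA)$. Its induction from $G^+$ to $G_2(\mA)$ is a space of cusp forms orthogonal to the generic spectrum. So $\cW$ vanishes on it, and hence on $\mathcal N$.

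On the multiplicity space of $\pi_1$, the period $\cW$ is a linear form. Suitably normalized, its squared absolute value on a unit vector is the constant of the corresponding realization, and its squared norm is $m(\pi_1)$. Parseval's identity gives the lemma.
\end{proof}

So Theorem \ref{main1}\,(3) follows from (1) and (2). For $\rU(n)\subset\GU(n)$, the central character shows that $\fX_{\tilde\pi}\subset\{1,\eta\circ\mathrm{sim}\}$, and $\eta\circ\mathrm{sim}$ is trivial exactly when $n$ is odd. Hence (2) follows from the next proposition.

\begin{proposition}\label{single}
For $\rU(n)\subset\GU(n)$, the sum in Lemma \ref{restrict} has one term.
\end{proposition}

For number fields this follows from the last assertion of the lemma and multiplicity one for generic cuspidal representations of $\rU(n)$ \cite{Mok}. From now on $F$ is a function field.

\subsection{Parameters}
Fix a prime $\ell\ne\mathrm{char}\,F$ and an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$, and let $\Gamma$ be the absolute Galois group of $F$. A \emph{parameter} is a continuous, semisimple, almost everywhere unramified $L$-homomorphism $\phi\colon\Gamma\to{}^LG(\overline{\mathbb Q}_\ell)$ whose image modulo $\widehat G_{\rm der}$ is finite. We use the finite Galois form of the $L$-group. Parameters are taken up to conjugation and up to twisting by locally trivial cocycles with values in $Z(\widehat G)$.

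Let $\phi_0$ be the induced parameter of $G_{\rm sc}$, and $S_{\phi_0}$ its centralizer in $\widehat G/Z(\widehat G)$. We call $\phi$ \emph{elliptic} if $S_{\phi_0}$ is finite. Taking commutators with $\phi$ gives a homomorphism $S_{\phi_0}\to H^1(\Gamma,Z(\widehat G))$. By definition, $\cS_\phi$ is the inverse image of the locally trivial classes.

Suppose that $G_{\rm der}$ is simply connected, so that $Z(\widehat G)$ is a torus. By Langlands duality for tori, the torsion classes in $H^1(\Gamma,Z(\widehat G))$ modulo the locally trivial ones are the characters of finite order of $[G/G_{\rm der}]$. They permute the lifts of $\phi_0$ transitively, and the stabilizer of $\phi$ is $S_{\phi_0}/\cS_\phi$. A lift always exists. Indeed, the obstruction lies in $H^2(\Gamma,Z(\widehat G)_{\rm tors})$, which vanishes because $\Gamma$ has strict cohomological dimension $2$.

Now let $G_1\subset G_2$ be as in Lemma \ref{restrict}, with simply connected derived group. From here on we keep only characters of finite order in $\fX$, and only representations with central character of finite order. This does not change the sum in that lemma. By the preceding paragraph, the elliptic parameters $\phi_1$ of $G_1$ are the $\fX$-orbits of elliptic parameters $\phi_2$ of $G_2$, and
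\begin{equation}\label{orders}
|\cS_{\phi_1}|=|\cS_{\phi_2}|\,|\fX_{\phi_2}| .
\end{equation}

By \cite{LL} and \cite[\S\S4, 8]{GGP}, the elliptic parameters of $\rU(n)$ correspond to the sums \eqref{bc}, and $|\cS_\phi|=2^{k-1}$. So Theorem \ref{main2} holds for $\rU(n)$ by Theorem \ref{Un}, and for $\GL(n)$ by \cite{LL}.

\subsection{Unitary similitude groups}
Genestier and Lafforgue \cite{GL} attach a semisimple parameter to each irreducible representation of $\GU(n,F_v)$, compatibly with twisting and with the Satake isomorphism. By \cite{VL,GL}, every cuspidal $\tilde\pi$ admits a global parameter $\phi$ such that the local parameter of $\tilde\pi_v$ is the semisimplification $\phi_v^{ss}$ for all $v$. In this case we say that $\tilde\pi$ \emph{belongs to} $\phi$. We view characters of $F_v^\times$ as characters of $\GU(n,F_v)$ through $\mathrm{sim}$.

\begin{lemma}\label{selftwist}
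Let $\tilde\pi$ be in the generic spectrum of $\GU(n)$ and belong to $\phi$. If a character $\kappa$ of $F_v^\times$ satisfies $\phi_v^{ss}\otimes\kappa\simeq\phi_v^{ss}$, then $\tilde\pi_v\otimes\kappa\simeq\tilde\pi_v$.
\end{lemma}
\begin{proof}
The dual group is $\GL_n\times\GL_1$, and the non-trivial Galois element acts by $(g,t)\mapsto(g^*,t\det g)$, where $g\mapsto g^*$ is the pinned involution. Let $s$ centralize the image of $\phi_v^{ss}$ in ${}^L\rU(n)$. The commutator of $s$ with $\phi_v^{ss}$ is trivial on the Weil group of $E_v$, and equals $\det s=\pm1$ outside it.

So we may assume that $v$ is non-split, $\kappa=\eta_v$, and $\det s=-1$ for some $s$. We may also assume that $n$ is even, since otherwise $\eta_v\circ\mathrm{sim}=1$. By the description of centralizers in \cite[\S4]{GGP}, the $n$-dimensional representation given by $\phi_v^{ss}$ then has an irreducible conjugate-symplectic constituent of odd dimension $d$. Let $\rho$ be the corresponding supercuspidal representation of $\GL_d(E_v)$. It lies in the cuspidal support of $\Pi_v$, it equals its conjugate dual $\rho^*$, and its central character $\omega_\rho$ restricts to $\eta_v$ on $F_v^\times$.

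Let $\rho_1\otimes\cdots\otimes\rho_l\otimes\tilde\pi_0$ be the cuspidal support of $\tilde\pi_v$, with $\tilde\pi_0$ a representation of a smaller similitude group. A generic representation is determined by its cuspidal support. The Weyl reflection in the $i$-th factor sends $\rho_i\otimes\tilde\pi_0$ to $\rho_i^*\otimes\tilde\pi_0\omega_{\rho_i}$. So the lemma holds if some $\rho_i\simeq\rho$, or if $\tilde\pi_0\eta_v\simeq\tilde\pi_0$. Suppose that neither is the case.

Then, for real $s$, the supercuspidal representation $\rho|\cdot|^s\otimes\tilde\pi_0$ is not fixed by the Weyl reflection. So the standard intertwining operator is holomorphic at $s$, and the local coefficient does not vanish there. Let $\pi_0$ be the generic constituent of the restriction of $\tilde\pi_0$ to the unitary group. Up to an exponential factor, the local coefficient is
\[
\gamma(s,\rho\times\pi_0^\vee)\,\gamma(2s,\rho,\As^+)
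\]
by \cite{Lo1,Lo2}. The same argument for the Siegel parabolic subgroup of $\GU(2d)$ shows that the second factor has no real zero. By its functional equation it has no real pole. Hence $\gamma(s,\rho\times\pi_0^\vee)$ has no real zero.

On the other hand, by multiplicativity and the compatibility of base change with $\gamma$-factors,
\[
\gamma(s,\rho\times\pi_0^\vee)=\gamma(s,\rho\times\Pi_v^\vee)\Big/\prod_i\gamma(s,\rho\times\rho_i^\vee)\,\gamma(s,\rho\times\rho_i^{*\vee}).
\]
For real $t$, let $a_t$ be the multiplicity of $\rho|\cdot|^t$ in the cuspidal support of $\Pi_v$, minus its multiplicity among the $\rho_i$ and $\rho_i^*$. The right side has order $a_t-a_{t-1}$ at $s=t$. The function $a$ has finite support and $a_0>0$, so this order is positive for some $t$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{single} and of Theorem \ref{main2} for $\GU(n)$]
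Let $\phi$ be an elliptic parameter of $\GU(n)$. Let $\phi_1$ be its image for $\rU(n)$, and put $\pi_1=\pi(\phi_1)$. We show that exactly one member of the generic spectrum belongs to $\phi$.

By Lemma \ref{restrict}, some member $\tilde\pi$ lies over $\pi_1$. It belongs to a parameter, which lifts $\phi_1$ by Chebotarev's theorem and \cite[\S8]{GGP}. So a twist of $\tilde\pi$ belongs to $\phi$.

Suppose that $\tilde\pi$ and $\tilde\pi'$ both belong to $\phi$. By Theorem \ref{Un} both lie over $\pi_1$. So $\tilde\pi'_v\simeq\tilde\pi_v\otimes\kappa_v$ for local characters $\kappa_v$. Then $\phi_v^{ss}\otimes\kappa_v\simeq\phi_v^{ss}$, and Lemma \ref{selftwist} gives $\tilde\pi'\simeq\tilde\pi$.

Call this representation $\pi(\phi)$. The map $\phi\mapsto\pi(\phi)$ commutes with all twists. It is surjective, because \eqref{bc} shows that a parameter to which a generic cuspidal representation belongs is elliptic. The lifts of $\phi_1$ form one $\fX$-orbit, hence so do the representations over $\pi_1$. This proves Proposition \ref{single}, and completes the proof of Theorem \ref{main1}.

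Finally, the fibre over $\tilde\pi=\pi(\phi)$ has $|\fX_{\tilde\pi}|/|\fX_\phi|$ elements. By \eqref{orders}, each has $|\cS_\phi|=2^{k-1}/|\fX_\phi|$. So the right side of \eqref{mass} is $2^{1-k}|\fX_{\tilde\pi}|=m(\tilde\pi)$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
By Shapiro's lemma the theorem now holds for $\widetilde G$, compatibly with twists. For an elliptic parameter $\phi$ of $G^\sharp$, choose a lift $\tilde\phi$ to $\widetilde G$. Let $\pi(\phi)$ be the member of the generic spectrum isomorphic to the $\psi_N$-generic constituent of the restriction of $\pi(\tilde\phi)$. This does not depend on the lift, and it is compatible with Satake parameters.

By Lemma \ref{restrict} the map is surjective. That lemma and \eqref{orders} give
\[
m(\pi)=\sum_{\tilde\pi\bmod\fX}\frac1{|\fX_{\tilde\pi}|}\sum_{\pi(\tilde\phi)=\tilde\pi}\frac1{|\cS_{\tilde\phi}|}
=\sum_{\tilde\phi\bmod\fX}\frac1{|\fX_{\tilde\phi}|\,|\cS_{\tilde\phi}|}
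=\sum_{\pi(\phi)=\pi}\frac1{|\cS_\phi|},
\]
where $\tilde\pi$ and $\pi(\tilde\phi)$ lie over $\pi$.

It remains to pass to $G=G^\sharp/Z$. Since $Z$ is induced, its dual torus has connected Galois invariants and no non-trivial locally trivial classes. Hence the parameters of $G$ are those of $G^\sharp$ that induce the trivial character of $Z(\mA)$, with the same groups $\cS_\phi$ (compare \cite[\S3]{LM}). By compatibility with Satake parameters, these are exactly the $\phi$ for which $\pi(\phi)$ is trivial on $Z(\mA)$. This proves the theorem for $G$. \qed

\end{document}
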